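# Stability of the Fermi Sea in 2-D: The Inverse-Square Tail beyond Perturbation Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exact ground state of a two-dimensional spin-½ Fermi gas whose repulsion has an arbitrary core and a weak tail $\lambda/r^2$, so that the scattering length is infinite. We prove a second-order formula for the energy in the thermodynamic limit, uniformly in the distance at which the tail is screened. For the pure $1/r^2$ potential the expansion parameter is $\sqrt\lambda$, and only a fraction $O(\sqrt\lambda\,|\log\lambda|)$ of the particles leaves the Fermi sea.

---

Whether weak repulsion can destroy the Fermi liquid in two dimensions has been debated since Anderson raised the question for the cuprates [1]. Baskaran [2] approached it through the ground state energy. He read two singular terms of the second-order shift as an induced potential $\lambda/r^2$. Since that potential has no finite scattering length, he argued that no expansion about the Fermi sea could be controlled. For short-range forces the expansion has been computed to second [3,4] and third [5] order. Its first-order term is a theorem [6], and its second-order term was recently proved as an upper bound [7]. All of these results need a finite scattering length, so none applies to the gas at which Baskaran's argument arrives.

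In this letter we obtain a controlled expansion for that gas, with matching upper and lower bounds. The logarithmic derivative of the zero-energy scattering solution, taken at distance $1/k_F$, replaces the scattering length. At large distances the tail adds only a Hartree term to the order considered, and the momentum distribution stays close to the Fermi step however far the tail extends.

The proof has three steps. We first use the Schrödinger equation of the exact ground state to exchange the core for a soft one. We then compute the energy of the soft gas, where Baskaran's singular terms supply one of the constants. Finally we restore the far part of the tail. A comparison with earlier work is given at the end.

In units $\hbar^2/2m=1$, the Hamiltonian is

$$H_R=-\sum_i\Delta_i+\sum_{i<j}V_R(x_i-x_j),\qquad V_R(x)=V(|x|)\,e^{-|x|^2/R^2}.\tag{1}$$

Here $V$ is measurable with values in $[0,\infty]$, and $V(r)=2\nu^2/r^2$ for $r>r_0\ge0$, so that $\lambda=2\nu^2$. Hard discs are allowed. The screening is needed because the tail is not integrable; for $\nu=0$ one may take $R=\infty$. Let $e_R$ be the lowest energy per area in a Dirichlet square of side $L\to\infty$ at total density $\rho=k_F^2/2\pi$. This limit exists [8].

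For $r>r_0$ define

$$4\pi g(r)=\min\Big\{\int_{|x|<r}\big(2|\nabla f|^2+Vf^2\big):\ f=1\text{ on }|x|=r\Big\}.\tag{2}$$

Then $g(r)=rf'(r)/f(r)$ for the regular zero-energy solution $f$, and $r\,g'(r)=\nu^2-g(r)^2$. Put $g=g(1/k_F)$, and let $\gamma_E$ be Euler's constant.

**Theorem.** *There are absolute constants $\varepsilon_0,C>0$ with the following property. Suppose that $\max(g,\nu,k_Fr_0)\le\varepsilon\le\varepsilon_0$ and $k_FR\ge1/\varepsilon$. Then*

$$\left|\frac{e_R}{\pi\rho^2}-\Big[1+g+\big(\tfrac34+\gamma_E-2\log2\big)g^2+\nu^2\big(2\log k_FR-\log2-\tfrac14\big)\Big]\right|\le C\varepsilon^{2+1/25}.\tag{3}$$

*Take any sequence of states with density tending to $\rho$ and energy per area tending to $e_R$. Let $n_L(k)\in[0,1]$ be their spin-averaged momentum distributions, and let $n^0=\mathbb 1(|k|\le k_F)$. Then*

$$\limsup_{L\to\infty}\int_{|k|\le2k_F}|k^2-k_F^2|\,|n_L-n^0|\,dk\le Ck_F^4\,\varepsilon^2\log^2\varepsilon,\qquad \limsup_{L\to\infty}\int|n_L-n^0|\,dk\le Ck_F^2\,\varepsilon|\log\varepsilon|.\tag{4}$$

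No constant depends on $R$ or on the core. For the pure inverse-square potential $f=r^\nu$, so $g=\nu=\sqrt{\lambda/2}$ and

$$e_R=\pi\rho^2\Big[1+\nu+\nu^2\big(2\log k_FR+\tfrac12+\gamma_E-3\log2\big)+O(\nu^{2+1/25})\Big].\tag{5}$$

For hard discs of radius $a$ with the tail attached, $g=\nu\coth\big(\nu\log\frac1{k_Fa}\big)$. This interpolates between $\nu$ and the usual inverse logarithm.

We now turn to the proof. Set $k_F=1$ and

$$\ell=\log(1/\varepsilon),\qquad b=\varepsilon^{13/24},\qquad\delta=\varepsilon^{1/12}.$$

The symbols $\lesssim$ and $O(\cdot)$ hide absolute constants. We drop terms that vanish as $L\to\infty$ at fixed $\varepsilon$. On the torus used below they do so uniformly in the potential and in the other parameters.

We begin with potentials of finite range. Call $v=v_c+\Theta$ *admissible* if:

- $v_c\ge0$ is radial and supported in $|x|\le b$, and its coupling $g_c$, defined by (2) at $r=b$, is at most $2\varepsilon$;
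- $\Theta$ is even and supported in $b<|x|\le\varepsilon^{-4}$, and $0\le\Theta\le2\varepsilon^2/|x|^2$.

Thus $\|\Theta\|_1\lesssim\varepsilon^2\ell$ and $\|\Theta\|_\infty\lesssim1$. Until further notice $v_c$ is bounded.

On the disc $B=\{|x|<2b\}$, let $f$ and $\omega$ be the radial solutions of

$$(-2\Delta+v_c)f=0,\quad f(b)=1,\qquad\qquad(-2\Delta+v_c)\omega=1,\quad\omega(2b)=0.$$

The function $rf'$ is nondecreasing and equals $g_c$ for $r\ge b$. This fact, the maximum principle and the divergence theorem give

$$0<f\le2,\quad 1-f\le g_c\log_+\frac br,\quad0\le\omega\le b^2,\quad\int v_c(f+\omega)\le4\pi(g_c+b^2)\lesssim\varepsilon.\tag{6}$$

We work in Fock space on a torus of side $L$, with fields $\psi_\sigma(x)$, density $n(x)$, number operator $N$ and interaction operator $\mathbb V$. Spin indices are often suppressed. For a Fourier multiplier $m$, write $\psi_m=m(-i\nabla)\psi$. By the anticommutation relations, $\|\psi_m(x)\|^2=L^{-2}\sum_k|m(k)|^2$.

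Let $\kappa\in[\frac12,2]$, $\xi=k^2-\kappa^2$ and $\mu\in[\frac14,5]$. Let $h$ be either $0$ or $-\frac12\zeta\xi$. Here $\zeta(k)\in[0,1]$ is a fixed smooth radial function equal to $1$ for $|k|\le2$ and to $0$ for $|k|\ge3$. The second choice is needed only for (4). Put

$$\mathcal K=d\Gamma(k^2+h-\mu)+\mathbb V-L^2E\ge0,$$

where $d\Gamma$ denotes second quantization and $E$ is the ground state energy per area.

Let $\Psi$ be a ground state with definite particle number and momentum, so that its expectation values are translation invariant. Define the vectors $u_n=\psi(x_1)\cdots\psi(x_n)\Psi$ and the operators $U(x)=\int v(x-z)n(z)\,dz\ge0$. Commuting $\mathcal K$ through the fields gives, with $p_i=-i\nabla_i$,

$$\Big[\sum_i\big(p_i^2+h(p_i)-\mu+U(x_i)\big)+\sum_{i<j}v(x_i-x_j)+\mathcal K\Big]u_n=0.\tag{7}$$

Our first estimate adapts the Schrödinger inequalities of [9].

**Lemma 1.** *One has $\|u_n\|\le C_n$ everywhere, and $\|u_n\|\le C_n(f+\omega)(x_1-x_2)$ when $x_1-x_2\in B$. In particular $\int v(x_1-x_2)\|u_n\|\,dx_1\le C_n\varepsilon$.*

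*Proof.* Let $M_n=\sup\|u_n\|$, the supremum including spins. It is finite by elliptic regularity. The kernel of $h$ has bounded $L^1$ norm, and $U,\mathcal K\ge0$. Hence (7) and Kato's inequality give

$$\big(-\Delta+v_c(x_1-x_2)\big)\|u_n\|\le C_nM_n,\qquad\Delta\|u_n\|^2\ge2\|\nabla u_n\|^2-C_nM_n^2.\tag{8}$$

Let $\mathcal Q$ be a cube of side $s$ centred at a configuration $X$. The first inequality gives
$$\|u_n(X)\|\le C_ns^2M_n+C_n\big(\mathrm{avg}_{\mathcal Q}\|u_n\|^2\big)^{1/2}.$$
The second, tested with a cutoff function, gives $\mathrm{avg}_{\mathcal Q}\|\nabla u_n\|^2\le C_{n,s}M_n^2$.

Divide the range of $x_1$ into squares of side $d$. The average of $\psi$ over such a square has operator norm $1/d$. Poincaré's inequality in $x_1$ therefore yields
$$\big(\mathrm{avg}_{\mathcal Q}\|u_n\|^2\big)^{1/2}\le M_{n-1}/d+C_{n,s}\,d\,M_n.$$
Choosing first $s$ and then $d$ small, we get $M_n\le C_nM_{n-1}$, with $M_0=1$.

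The second claim follows from (8) by the maximum principle on $\{x_1-x_2\in B\}$. The third follows from (6). ∎

Fix a smooth radial $\chi(k)\in[0,1]$ equal to $1$ for $|k|\le10$ and to $0$ for $|k|\ge20$. Put $\psi^{\rm lo}=\psi_\chi$, which is a bounded operator, and $\psi^{\rm hi}=\psi-\psi^{\rm lo}$. For a given pair of spins set
$$u(r)=\psi_\tau(X-\tfrac r2)\,\psi_\sigma(X+\tfrac r2)\Psi,\qquad w=\psi_\tau^{\rm lo}(X)\,\psi_\sigma^{\rm lo}(X)\Psi.$$
Note that $w=0$ if $\sigma=\tau$.

**Lemma 2.** *One has*

$$\|\psi^{\rm hi}(x)\Psi\|\lesssim\varepsilon,\qquad\mathrm{avg}_{x-y\in B}\|\psi^{\rm hi}(y)\psi^{\rm hi}(x)\Psi\|^2\lesssim\varepsilon^2\ell^2,\qquad\mathrm{avg}_{r\in B}\|u(r)-w\|^2\lesssim b^2.\tag{9}$$

*Proof.* For $j\ge0$ let $\psi_j$ be the part of $\psi$ with $10\cdot2^j<|k|\le10\cdot2^{j+1}$, so that $\|\psi_j\|\lesssim2^j$. Put $S_j=2^j\max_\sigma\|\psi_j(x)\Psi\|$ and $S=\sup_jS_j$, which is finite because the kinetic energy is.

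Expand $\psi(z)$ in shells, and in each product let the higher shell act on $\Psi$ first. This gives
$$\|\psi(z)\psi_j(x)\Psi\|\lesssim\sum_{i\ge j}2^{j-i}S_i\lesssim S.$$
Now use $\langle\psi_j(x)\Psi,\mathcal K\psi_j(x)\Psi\rangle\ge0$ together with (7), translation invariance and Lemma 1:
$$4^j\|\psi_j(x)\Psi\|^2\lesssim\sum_\tau\int v(x-z)\,\|\psi_\tau(z)\psi_j(x)\Psi\|\,\|\psi_\tau(z)\psi(x)\Psi\|\,dz\lesssim\varepsilon S.$$
Hence $S\lesssim\varepsilon$, which proves the first bound.

For the second, choose $J$ with $2^J\approx\varepsilon^{-3}$. Split $\psi^{\rm hi}=\psi'+\psi''$, where $\psi''$ has multiplier $1-\chi(2^{-J}k)$. The same ordering of shells gives $\|\psi'\psi'\Psi\|\lesssim J\varepsilon$. It also gives $\|\psi'\psi''\Psi\|+\|\psi^{\rm lo}\psi''\Psi\|\lesssim\varepsilon$.

It remains to bound $\psi(y)\psi''(x)\Psi$. Let $N_B$ count the particles in $x+B$. The kernel of $\psi''$ is a measure of bounded total variation, so $\|N_B\psi''(x)\Psi\|\lesssim1$ by Lemma 1. Therefore
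$$\int_{x+B}\|\psi(y)\psi''(x)\Psi\|^2dy\le\|\psi''(x)\Psi\|\,\|N_B\psi''(x)\Psi\|\lesssim2^{-J}\varepsilon\lesssim\varepsilon^2b^2 .$$

The third bound follows from the first two, since $\|\psi^{\rm lo}(x)-\psi^{\rm lo}(X)\|\lesssim|x-X|$ and $\varepsilon\ell\lesssim b$. ∎

We can now soften the core. Let $W=\mathbb 1(|x|\le b)/\pi b^2$, and choose $\beta\ge0$ so that $\beta W$ has the same coupling $g_c$ as $v_c$. The scattering solution of $\beta W$ is a Bessel function, so $g_c=zI_1(z)/I_0(z)$ with $z^2=\beta/2\pi$. Thus

$$\beta/4\pi=g_c+\tfrac14g_c^2+O(\varepsilon^3).\tag{10}$$

**Lemma 3.** *Replacing $v_c$ by $\beta W$ changes $E$ by $O(\varepsilon^{2+1/12})$.*

*Proof.* Interpolate by $v_t=tv_c+\beta(t)W$, with $\beta(t)$ chosen to keep the coupling equal to $g_c$. By (2) and the implicit function theorem, $\beta(t)$ is $C^1$ and nonincreasing, with $\beta(0)=\beta$ and $\beta(1)=0$. In this proof $f$, $\omega$ and $\Psi$ belong to the core $v_t$, and a dot denotes $\partial_t$.

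Fix two spins. Let $P(r)^2$ and $\phi(r)$ be the angular averages of $\|u(r)\|^2$ and of $\mathrm{Re}\langle w,u(r)\rangle$. We claim that on $B$
$$(-2\Delta+v_t)P\le C,\qquad|(-2\Delta+v_t)\phi|\le C.$$

The first inequality follows from (8) and Kato's inequality for the angular $L^2$ norm.

For the second, take the inner product of (7), for $n=2$, with $w$. The terms containing $h$, $\mu$ and $\Theta$ are bounded. The centre-of-mass Laplacian can be moved onto $w$, where it is bounded. Next,
$$|\langle w,U(x)u_2(x,y)\rangle|\le\sum_\tau\int v(x-z)\,\|\psi_\tau(z)w\|\,\|u_3(z,x,y)\|\,dz\lesssim\varepsilon$$
by Lemma 1. Finally $\langle w,\mathcal Ku\rangle=\langle\mathcal Kw,u\rangle$, and $w$ is the integral of $u_2(x',y')$ against a fixed Schwartz kernel. We therefore evaluate $\mathcal Kw$ by (7) again. The derivatives fall on the kernel, the term $v(x'-y')$ is controlled by Lemma 1, and the terms $U(x')$ and $U(y')$ are bounded as just above. This proves the claim.

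By (9) there is a radius $r_1\in[b,2b]$ on which the angular average of $\|u-w\|^2$ is $O(b^2)$. That is,
$$2\phi(r_1)-\|w\|^2=P(r_1)^2-O(b^2).$$
Put $\tilde f=f/f(r_1)$. For $r\le r_1$ the maximum principle gives $P\le P(r_1)\tilde f+C\omega$ and $\phi\ge\phi(r_1)\tilde f-C\omega$. Also $P^2\ge2\tilde f\phi-\tilde f^2\|w\|^2$, because $\|u-\tilde fw\|^2\ge0$. With $A=P(r_1)^2/f(r_1)^2$, these bounds combine to

$$|P^2-Af^2|\lesssim b^2f^2+f\omega+\omega^2\qquad(r\le b).\tag{11}$$

Since the coupling is fixed, $\dot f=0$ for $r\ge b$. Differentiating the equations for $f$ and $\omega$ then gives
$$\int\dot v_tf^2=0,\qquad\int\dot v_tf\omega=-\int_B\dot f,\qquad\int\dot v_t\omega^2=-\int_B\dot\omega.$$

The energy is Lipschitz in $t$. By the Hellmann–Feynman theorem, $\dot E=\frac12\sum_{\sigma,\tau}\int\dot v_tP^2$ almost everywhere. The term $Af^2$ drops out of this integral. Using (11) and $|\dot v_t|\le\dot v_t+2|\dot\beta|W$, we obtain
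$$|\dot E|\lesssim-\int_B\dot f-\int_B\dot\omega+C|\dot\beta|b^2.$$
By (6), the integral over $t$ is $O(\varepsilon b^2+b^4)=O(\varepsilon^{2+1/12})$. ∎

We next compute the energy of the soft gas. From here to Eq. (19), $v=\beta W+\Theta$, and $\mathbb V$ and $U$ are built from this $v$. Put $\varrho=\kappa^2/2\pi$ and $\varrho_0=\varrho/2$. Let $\Psi$ be a ground state, with energy $E(t)$ per area, of
$$d\Gamma(\xi+h)+t(\mathbb V-\beta\varrho_0N),\qquad0\le t\le1.$$
Lemmas 1 and 2 apply, with potential $tv$ and $\mu=\kappa^2+t\beta\varrho_0$.

For almost every $t$, $E'(t)$ equals $G(t)=L^{-2}\langle\mathbb V-\beta\varrho_0N\rangle$. By (9), pairs of equal spin contribute $O(\varepsilon b^2)$ to the interaction $\beta W$. With $\tilde n_\sigma=n_\sigma-\varrho_0$ we thus have

$$G(t)=-\beta\varrho_0^2+\beta Q+\tfrac12\sum_{\sigma,\tau}\int\Theta\,\|u(r)\|^2dr+O(\varepsilon b^2),\qquad Q=\int W(x-y)\langle\tilde n_\uparrow(x)\tilde n_\downarrow(y)\rangle\,dy.\tag{12}$$

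As in [10], write $\psi=a_++a_-^\dagger$, where $a_+$ contains the modes with $\xi>0$. Both $a_\pm$ annihilate the Fermi sea, $a_-$ is bounded, and
$$\tilde n=a_+^\dagger a_+-a_-^\dagger a_-+a_+^\dagger a_-^\dagger+a_-a_+.$$
Let $a$ and $a'$ stand for operators $a_\pm$, possibly modified by a multiplier that is bounded by $1$ and equals $1$ for $|k|\ge10$. Let $Y$ be the supremum of $\|a(x)a'(y)\Psi\|$. When both operators are of type $a_+$, the norm is understood as a root mean square with weight $W(x-y)$. Finally, put
$$D=L^{-2}\sum_{k,\sigma}|\xi|\,\big|\langle n_{k\sigma}\rangle-\mathbb 1(\xi\le0)\big|.$$

**Lemma 4.** *One has $D\lesssim\varepsilon^2\ell^2$, $\|a\Psi\|\lesssim\varepsilon^{1/2}\ell$, $|Q|\lesssim Y\lesssim\varepsilon\ell^2$, and*

$$Q=2\,\mathrm{Re}\int W(x-y)\,\langle a_{-\uparrow}(x)a_{+\uparrow}(x)a_{-\downarrow}(y)a_{+\downarrow}(y)\rangle\,dy+O(\varepsilon^{3/2}\ell^3).\tag{13}$$

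*Proof.* By (9), products containing a factor $\psi^{\rm hi}$ contribute $O(\varepsilon\ell)$ to $Y$. In particular $Y\lesssim1$.

Split the remaining modes into the shell $|\xi|\le\varepsilon$ and $O(\ell)$ dyadic shells $e<|\xi|\le2e$. The part of $a$ in a dyadic shell has operator norm $O(e^{1/2})$, and its norm on $\Psi$ is at most $(D/e)^{1/2}$. The innermost part has operator norm $O(\varepsilon^{1/2})$. All these operators anticommute, so the shell of higher energy can act first. Summing over shells gives
$$Y\lesssim\ell\,(D^{1/2}+\varepsilon),\qquad\|a\Psi\|^2\lesssim\varepsilon+D/\varepsilon.$$

Normal ordering $\tilde n_\uparrow\tilde n_\downarrow$ produces no contractions, because the spins differ. The terms with four annihilators or four creators are those displayed in (13), and they are $O(Y)$. Terms with two of each are $O(Y^2)$. In the other terms, one of the three operators of the same kind is the bounded $a_-$ or its adjoint, so these terms are $O(Y\sup\|a\Psi\|)$. Hence $|Q|\lesssim Y$.

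Use the Fermi sea as a trial state. It satisfies (12) with $Q=0$, and $\xi+h=(1-\zeta/2)\xi$. Therefore
$$\tfrac12D\lesssim\varepsilon|Q|+\varepsilon^2\ell\lesssim\varepsilon\ell\,D^{1/2}+\varepsilon^2\ell.$$
This gives $D\lesssim\varepsilon^2\ell^2$, and the other bounds follow. ∎

Since $E(1)\ge E(0)+G(1)$, Lemma 4 already shows that

$$E(1)\ge E(0)-\beta\varrho_0^2-C\varepsilon^2\ell^2.\tag{14}$$

This is all we need for $h\ne0$, so in the next two lemmas $h=0$. Let $\Gamma_n(X,X')=\langle u_n(X),u_n(X')\rangle$, and let $\Gamma_n^0$ be its value in the Fermi sea.

**Lemma 5.** *For $n=2,3$, one has $\sup|\Gamma_n-\Gamma_n^0|\lesssim\varepsilon/b=\varepsilon^{11/24}$.*

*Proof.* We have $\|v\|_1+\|v\|_2\lesssim\varepsilon/b$. Normal ordering $U(x)^2$ and using Lemma 1 gives $\|U(x_i)u_n\|\lesssim\varepsilon/b$. Solving (7) on the modes with $|p_1|\ge10$ gives
$$(1-\chi(p_1))u_n=-t\int_0^\infty(1-\chi(p_1))\,e^{-s(\sum_ip_i^2-n\mu)}\,e^{-s\mathcal K}\Big[\sum_{i<j}v(x_i-x_j)+\sum_iU(x_i)\Big]u_n\,ds.$$

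The operator $e^{-s\mathcal K}$ is a contraction. The kernel acting on $x_1$, including the factor $e^{sn\mu}$, has $L^1$ norm $O(e^{-s})$ and $L^2$ norm $O(s^{-1/2}e^{-s})$. The other variables carry heat kernels, with $L^1$ norm $1$ and $L^2$ norm $O(1+s^{-1/2})$. Use the $L^1$ norms for the terms $U(x_i)$, and Cauchy–Schwarz in $x_i$ for the terms $v(x_i-x_j)$. The result is $\|(1-\chi(p_1))u_n\|\lesssim\varepsilon/b$.

We may therefore replace every field in $\Gamma_n$ by $\psi^{\rm lo}$, at a cost $O(\varepsilon/b)$. Normal ordering these bounded operators with respect to the Fermi sea gives $\Gamma_n^0$, plus terms bounded by $C\sup\|a\Psi\|\lesssim\varepsilon^{1/2}\ell$. ∎

Write $n_k=\mathbb 1(|k|\le\kappa)$ and $j(z)=2J_1(z)/z$, so that $\hat W(q)=j(b|q|)$. Define

$$I=\int\frac{dk\,dk'\,dq}{(2\pi)^6}\;\hat W(q)^2\,\frac{n_kn_{k'}(1-n_{k+q})(1-n_{k'-q})}{\Omega},\qquad\Omega=2q\cdot(q+k-k').\tag{15}$$

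**Lemma 6.** *One has $Q=-2t\beta I+O(\varepsilon^{1+1/24}\ell^2)$.*

*Proof.* We represent the energy denominator by an integral over imaginary time, as in [7,11]. Let $\vartheta$ be a smooth step equal to $0$ below $1$ and to $1$ above $2$. Put $m_s^\pm=\vartheta(\pm\xi/\delta)e^{-s|\xi|}$ and
$$A_s=\int W(x-y)\,\psi^\dagger_{\uparrow,m_s^-}(x)\,\psi^\dagger_{\downarrow,m_s^-}(y)\,\psi_{\downarrow,m_s^+}(y)\,\psi_{\uparrow,m_s^+}(x)\,dy.$$

The integral in (13) equals $\langle A_0\rangle+O(\delta^{1/2}Y)$. To see this, insert the four cutoffs one at a time. Each difference contains a shell operator of norm $O(\delta^{1/2})$ and a bounded operator of type $a_-$. The two remaining factors are bounded by $Y$.

We have $[d\Gamma(\xi),A_s]=\partial_sA_s$ and $[N,A_s]=0$. Since $\Psi$ is an eigenvector,

$$\langle A_0\rangle=t\int_0^\infty\langle[\mathbb V,A_s]\rangle\,ds.\tag{16}$$

For $\Phi'=\psi_\downarrow(y')\psi_\uparrow(x')$ and $\Phi''=\psi_\downarrow(y'')\psi_\uparrow(x'')$,
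$$[\mathbb V,\Phi'^\dagger\Phi'']=\Phi'^\dagger\big[v(x'-y')-v(x''-y'')+U(x')+U(y')-U(x'')-U(y'')\big]\Phi''.$$
So the right side of (16) is a linear functional of $\Gamma_2$ and $\Gamma_3$. We bound its total weight.

Let $K_s^\pm$ be the kernels of $m_s^\pm$. For the part of $m_s^\pm$ cut off by $\chi$, use the inequality $\|\check m\|_1\lesssim\|m\|_2^{1/2}\|\Delta m\|_2^{1/2}$. The rest of $m_s^+$ is treated as in Lemma 5. This gives
$$\|K_s^\pm\|_1\lesssim c_s:=\delta^{-1}e^{-s\delta/2},\qquad\|K_s^-\|_2\lesssim1,\qquad\|K_s^+\|_2^2\lesssim1+1/s.$$
Since $\|v\|_1\lesssim\varepsilon$, the weights are as follows:

- the $U$ terms have weight $O(\varepsilon c_s^4)$;
- the term $v(x'-y')$ has weight $O(\varepsilon c_s^2)$;
- the term $v(x''-y'')$ has weight at most $C\varepsilon c_s^2\,\big\||K_s^+|*W*|K_s^+|\big\|_\infty\lesssim\varepsilon c_s^2\min(1+1/s,\ b^{-2}\delta^{-2})$.

Their integral over $s$ is $O(\varepsilon\delta^{-5})$. By Lemma 5, we may evaluate the right side of (16) in the Fermi sea, at a cost $O(\varepsilon\delta^{-5}\varepsilon^{11/24})=O(\varepsilon^{1+1/24})$.

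In the Fermi sea $\langle[\mathbb V,A_s]\rangle=-\langle A_s\mathbb V\rangle$. Hence (16) becomes $-t$ times the integral (15), with $\hat W^2$ replaced by $\hat W\hat v$ and with the four cutoffs $\vartheta$ inserted.

On the domain of (15), $\Omega$ is the sum of the four values of $|\xi|$. The function $1/(|\xi_k|+|\xi_p|)$ is locally integrable in $(k,p)$, and $\Omega\gtrsim q^2$ for $|q|\ge10$. Therefore the integral of $|\hat W|/\Omega$ over this domain is $O(\ell)$. It is $O(\delta\ell)$ if one of the four momenta is confined to $|\xi|\le2\delta$. We can thus drop $\hat\Theta$ at a cost $O(\varepsilon^2\ell^2)$, and remove the cutoffs at a cost $O(\varepsilon\delta\ell)$. ∎

We now evaluate $I$. Replace $1/\Omega$ by $\mathrm{Re}\,(\Omega+i\eta)^{-1}$, which is justified as $\eta\downarrow0$ by monotone convergence, and multiply out the Pauli factors. The term with four occupation numbers vanishes, because exchanging initial and final momenta reverses the sign of $\Omega$.

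The two terms with three occupation numbers are equal. With $p=k+q$, so that $|p|,|k|\le\kappa$, the integral over $k'$ is the Hilbert transform of a semicircle:

$$\lim_{\eta\downarrow0}\mathrm{Re}\int\frac{n_{k'}\,dk'}{2q\cdot(p-k')+i\eta}=\pi\,\frac{p\cdot(p-k)}{|p-k|^2}.\tag{17}$$

The regularized integral is $O(1/|q|)$, so dominated convergence applies. Equation (17) is the singular term of [2,12]. Adding the same expression with $p$ and $k$ interchanged gives the constant $\pi$. The two terms therefore contribute $-\pi(\pi\kappa^2)^2+O(b^2)$ to $(2\pi)^6I$.

In the term with two occupation numbers, put $z=|k-k'|$. After the angular integration in $q$, the radial integrand is dominated by $\pi\hat W^2|q^2-z^2|^{-1/2}$. The limit is
$$\pi\int_z^\infty\frac{j(bq)^2\,dq}{\sqrt{q^2-z^2}}=\pi\log2+\pi\int_{bz}^\infty j(s)^2\frac{ds}s+O(b^2\ell).$$

Now $j(s)^2$ is the mean of $J_0(s|x-y|)$ over two points of the unit disc, and the mean of $\log|x-y|$ is $-\frac14$. Together with $\int_z^\infty J_0(sr)\,ds/s=-\log(zr/2)-\gamma_E+O(z^2r^2)$, this gives

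$$\int_z^\infty j(s)^2\frac{ds}s=\log\frac2z-\gamma_E+\frac14+O(z^2).\tag{18}$$

The mean of $\log|k-k'|$ over the Fermi sea is $\log\kappa-\frac14$. Collecting terms,

$$I=\frac{\varrho^2}{16\pi}\Big(\log\frac4{b\kappa}-\gamma_E-\frac12\Big)+O(b^2\ell).\tag{19}$$

We insert Lemma 6 into (12), use Lemma 5 in the term containing $\Theta$, and integrate over $t$. In the Fermi sea, $\sum_{\sigma,\tau}\|u(r)\|^2=\frac12\varrho^2\big(2-j(\kappa|r|)^2\big)$. Define $\mu_\varrho=2\pi\varrho+\beta\varrho/2$ and

$$F(\varrho)=\pi\varrho^2+\frac{\beta\varrho^2}4-\frac{\beta^2\varrho^2}{16\pi}\Big(\log\frac4{b\kappa}-\gamma_E-\frac12\Big)+\frac{\varrho^2}4\int\Theta(x)\big(2-j(\kappa|x|)^2\big)dx.\tag{20}$$

With Lemma 3 and (14), we conclude that for every admissible potential the energy $E$ at chemical potential $\mu_\varrho$ satisfies

$$E+\mu_\varrho\varrho=F(\varrho)+O(\varepsilon^{2+1/25})\qquad(h=0),\tag{21}$$

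$$E+\mu_\varrho\varrho\ge F(\varrho)+2\int h\,n_k\frac{dk}{(2\pi)^2}-C\varepsilon^2\ell^2\qquad(h\ne0).\tag{22}$$

No estimate has involved $\sup v_c$. For an unbounded core, apply (21) and (22) to $\min(v_c,n)$ and let $n\to\infty$ at fixed $L$. Both $E$ and $g_c$ converge, by monotone convergence of quadratic forms. So (21) and (22) hold for hard cores too.

We also need (21) at fixed mean density. Let $\tilde e(\varrho)$ be the infimum of the energy per area over translation-invariant mixed states that commute with $N$ and have mean density $\varrho$. This function is convex and finite for the densities in question, so $\tilde e(\varrho)=\sup_\mu\,[E(\mu)+\mu\varrho]$.

The number $\mu_\varrho$ is the derivative of the first two terms of (20). The other two terms have Lipschitz constant $O(\varepsilon^2\ell)$. Hence
$$E(\mu_{\varrho'})+\mu_{\varrho'}\varrho\le F(\varrho)-\pi(\varrho-\varrho')^2+C\varepsilon^2\ell\,|\varrho-\varrho'|+C\varepsilon^{2+1/25}.$$
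For $\varrho$ near $\rho$, this bound and concavity in $\mu$ place the supremum inside the range covered by (21). Therefore

$$\tilde e(\varrho)\le F(\varrho)+C\varepsilon^{2+1/25}.\tag{23}$$

It remains to restore the full tail. Take $v_c=V_R\,\mathbb 1(|x|\le b)$. The equation $rg'=\nu^2-g^2$ holds on $[b,1]$, and by (2) the Gaussian factor changes the coupling by a relative amount $O(b^2/R^2)$. Thus

$$g_c=g+(g^2-\nu^2)\log(1/b)+O(\varepsilon^3\ell^2)\le2\varepsilon.\tag{24}$$

Let $F_R$ be the value of (20) at $\varrho=\rho$, with $\Theta$ replaced by $V_R\,\mathbb 1(|x|>b)$. We show that $e_R=F_R+O(\varepsilon^{2+1/25})$.

For the lower bound, take $\Theta=V_{1/\varepsilon}\,\mathbb 1(b<|x|\le\varepsilon^{-4})$ and
$$\Pi(x)=2\nu^2\int_{R^{-2}}^{\varepsilon^2}e^{-s|x|^2}ds.$$
Then $\Pi$ is positive definite, $0\le\Pi\le2\varepsilon^4$, and $V_R\ge v+\Pi-2\varepsilon^4\,\mathbb 1(|x|\le b)$.

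Apply positive definiteness to the particle density minus a uniform density $\rho$ on a slightly larger square. This is Onsager's argument [13], and it gives
$$\sum_{i<j}\Pi(x_i-x_j)\ge\tfrac12\rho^2L^2\int\Pi-\varepsilon^4N-o(L^2).$$
Next, $n$ fermions in a unit Neumann square have kinetic energy at least $cn^2-Cn$. So the number of pairs closer than $b$ is at most $C(-\sum_i\Delta_i+N)$. Writing $H_v$ for the Hamiltonian with potential $v$, we obtain

$$H_R\ge(1-C\varepsilon^4)H_v+\tfrac12\rho^2L^2\int\Pi-C\varepsilon^4L^2-o(L^2).\tag{25}$$

Embed the Dirichlet square in a torus of side $L+\sqrt L$. By (21), $H_v/L^2\ge F(\rho)-C\varepsilon^{2+1/25}$. Since $j(|x|)^2$ is integrable, $F(\rho)+\frac12\rho^2\int\Pi=F_R+O(\varepsilon^4)$. This proves the lower bound.

For the upper bound, tile the plane by square cells of side $\Lambda=\varepsilon^{-3}$. Choose a function $0\le\theta\le1$ on one cell, with $|\nabla\theta|\lesssim1$. It vanishes within distance $1$ of the boundary and equals $1$ beyond distance $2$. Put
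$$c=\Lambda^{-2}\int\theta^2=1-O(1/\Lambda),\qquad M(x)=\frac{\int\theta(y)^2\theta(y+x)^2dy}{\int\theta^2}\le1.$$
This time take $\Theta=V_RM\,\mathbb 1(|x|>b)$, which is admissible.

By (23), there is a translation-invariant state on a large torus with density $\rho/c$ and energy per area at most $F(\rho)+C\varepsilon^{2+1/25}$. Geometric localization [14] gives a state on the cell that commutes with $N$ and has density matrices $\theta^{\otimes n}\Gamma_n\theta^{\otimes n}$. Place an independent copy in every cell. The resulting mean density is exactly $\rho$.

Within a cell, localization multiplies the pair potential by $M$ and adds $O(1/\Lambda)$ to the kinetic energy per area. The energy inside the cells is therefore at most $F(\rho)+C\varepsilon^{2+1/25}$ per area.

Different cells are uncorrelated, so their interaction per area is
$$\frac12\int_{|x|>b}V_R(x)\big[Z(x)-\rho^2M(x)/c\big]dx.$$
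Here $Z$ is the autocorrelation of the periodic density profile. It is periodic with mean $\rho^2$, and $|Z-\rho^2|\lesssim1/\Lambda$.

We may replace $Z$ by $\rho^2$. On $|x|\lesssim\Lambda$ this costs $O(\varepsilon^2\ell/\Lambda)$. Farther out, subtract from $V_R$ its mean on each cell. The cost there is at most $C\int_{|x|>\Lambda}|\nabla V_R|\lesssim\varepsilon^2/\Lambda$, uniformly in $R$.

Since $1-M\lesssim(1+|x|)/\Lambda$ and $j(|x|)^2\lesssim(1+|x|)^{-3}$, the total energy per area is at most $F_R+C\varepsilon^{2+1/25}$. By the law of large numbers, the particle number per area converges to $\rho$ in probability. As $H_R\ge0$, there is a sequence of sectors of fixed particle number with density tending to $\rho$ and with the same bound on the energy. This proves the upper bound.

To evaluate $F_R$, use (18) and $\int_b^\infty e^{-r^2/R^2}dr/r=\log(R/b)-\gamma_E/2+O(b^2/R^2)$. Together with (10), these give
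$$\frac{F_R}{\pi\rho^2}=1+g_c-g_c^2\Big(\log\frac4b-\gamma_E-\frac34\Big)+\nu^2\Big(2\log R+\log\frac1b-\log2-\frac14\Big)+O(\varepsilon^3\ell).$$
On inserting (24), the terms in $\log b$ cancel and we obtain (3).

For (4), consider the given sequence of states and the potential $v$ of (25). That inequality and the upper bound on $e_R$ show that $\langle H_v\rangle/L^2\le F(\rho)+C\varepsilon^{2+1/25}$. Now apply (22) with $\kappa=1$ on the torus of side $L+\sqrt L$. The kernel of $h$ decays rapidly, so the embedding changes $\langle d\Gamma(h)\rangle$ by $o(L^2)$. Subtracting the two bounds gives
$$\limsup_{L\to\infty}\int\zeta\,\xi\,(n_L-n^0)\,dk\lesssim\varepsilon^2\ell^2.$$
The integrand is nonnegative, so this is the first part of (4).

The shell $|\xi|\le\varepsilon\ell$ has area $O(\varepsilon\ell)$. By the bound just proved, the holes outside this shell also have weight $O(\varepsilon\ell)$. The particles above the Fermi surface are as numerous as the holes. This gives the second part of (4) and completes the proof. ∎

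The square root in (5) is special to two dimensions. The regular solution for the potential $\lambda/r^2$ behaves as $r^s$, with $s(s+d-2)=\lambda/2$. In three dimensions $s$ is analytic at $\lambda=0$. The same is true for the fermionic branch in one dimension, which is Sutherland's solvable model [15]. For $d=2$ the two roots merge at $\lambda=0$, and the repulsive one is $s=\nu$.

In conclusion, we compare our result with earlier work. Baskaran [2] was right that ordinary perturbation theory in $\lambda$ fails for the pure inverse-square gas, since (5) starts with $\sqrt\lambda$. That term, however, comes from short distances, and a controlled expansion in $\nu$ exists. The large-distance part of the tail enters (3) only through the Hartree term $2\pi\nu^2\rho^2\log k_FR$, and the bounds (4) do not deteriorate as $R\to\infty$. Stamp [12] observed that the two singular terms have a regular sum. That sum is how they enter the exact energy, through (17).

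Our formula also shows that the tail cannot simply be added to the bare potential as an effective interaction. For dilute hard discs, a tail of the order proposed in [2] has $\nu=s/\log(1/k_Fa)$ with $s>0$ fixed. Attached at the core, it multiplies the first-order energy shift by $s\coth s>1$. It also adds a term that grows without bound with $R$.

Our work differs from the rigorous short-range results [6,7] as follows.

i) Those results require a finite scattering length. Equations (3) and (4) cover the inverse-square tail, including the crossover between $g\approx1/\log(1/k_Fa)$ and $g\approx\nu$.

ii) Replacing the core by a soft potential is a known strategy, carried out in [7] with a Jastrow trial state. We do it by a deformation at fixed coupling in the exact ground state, which gives both bounds at once.

iii) For $\nu=0$, Eq. (3) reduces to the formula of [3,4]. For potentials of finite range and equal spin densities, it thus also supplies the second-order lower bound expected in [7]. The upper bound of [7] has a smaller remainder and allows unequal spin densities. We have not optimized the exponent $1/25$.

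We do not claim a discontinuity of $n(k)$ at $k_F$. Equation (4) limits any rearrangement of the Fermi sea to a fraction $O(\varepsilon|\log\varepsilon|)$ of the particles. It does not resolve smaller scales, where Kohn–Luttinger pairing is expected even for short-range repulsion [16].

---

[1] P. W. Anderson, Phys. Rev. Lett. **64**, 1839 (1990); **65**, 2306 (1990).

[2] G. Baskaran, *Failure of Fermi Liquid Theory in 2-D: A Signal from Perturbation Theory*, preprint IMSc/94/17 (1994).

[3] P. Bloom, Phys. Rev. B **12**, 125 (1975).

[4] J. R. Engelbrecht, M. Randeria and L. Zhang, Phys. Rev. B **45**, 10135 (1992).

[5] S. R. Beane, G. Bertaina, R. C. Farrell and W. R. Marshall, *Toward precision Fermi liquid theory in two dimensions*, arXiv:2212.05177.

[6] E. H. Lieb, R. Seiringer and J. P. Solovej, Phys. Rev. A **71**, 053605 (2005).

[7] C. Hainzl, F. Saxler and R. Seiringer, *The Huang–Yang formula for a two-dimensional Fermi gas: upper bound*, arXiv:2606.03356.

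[8] D. Ruelle, *Statistical Mechanics: Rigorous Results* (Benjamin, 1969); D. W. Robinson, *The Thermodynamic Pressure in Quantum Statistical Mechanics* (Springer, 1971). We use only that, for a nonnegative and rapidly decaying pair potential at densities below close packing, the Dirichlet ground state energy per area converges whenever $N/L^2\to\rho$.

[9] M. Hoffmann-Ostenhof and T. Hoffmann-Ostenhof, Phys. Rev. A **16**, 1782 (1977).

[10] M. Falconi, E. L. Giacomelli, C. Hainzl and M. Porta, Ann. Henri Poincaré **22**, 2283 (2021).

[11] E. L. Giacomelli, C. Hainzl, P. T. Nam and R. Seiringer, *The Huang–Yang formula for the low-density Fermi gas: upper bound* (2024), and *The Huang–Yang conjecture for the low-density Fermi gas* (2025). These papers prove the second-order formula for short-range forces in three dimensions.

[12] P. C. E. Stamp, J. Phys. I France **3**, 625 (1993).

[13] L. Onsager, J. Phys. Chem. **43**, 189 (1939). Our separation of the far tail follows the approach of J. L. Lebowitz and O. Penrose, J. Math. Phys. **7**, 98 (1966).

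[14] J. Dereziński and C. Gérard, Rev. Math. Phys. **11**, 383 (1999); M. Lewin, J. Funct. Anal. **260**, 3535 (2011). For every state on Fock space and every function $0\le\theta\le1$, there is a state whose reduced density matrices are $\theta^{\otimes n}\Gamma_n\theta^{\otimes n}$.

[15] B. Sutherland, Phys. Rev. A **4**, 2019 (1971). For the flow equation $rg'=\nu^2-g^2$ and the merging of its fixed points, see D. B. Kaplan, J.-W. Lee, D. T. Son and M. A. Stephanov, Phys. Rev. D **80**, 125005 (2009).

[16] W. Kohn and J. M. Luttinger, Phys. Rev. Lett. **15**, 524 (1965); A. V. Chubukov, Phys. Rev. B **48**, 1097 (1993).
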